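\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Orth}{O}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Span}{Span}

\title{Action of Weyl group and compact space forms\\ of signature $(p,p-2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
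We show that for $p\geq 3$ the pseudo-Riemannian hyperbolic space $\HH^{p,p-2}$ has no compact quotient. This covers $\HH^{4,2}$ and $\HH^{8,6}$, where the known topological obstructions vanish, and it completes the proof of Kobayashi's space form conjecture in dimension at most~$9$. The obstruction comes from the longest element of the Weyl group of $\SO(p,p-1)$, which for even $p$ acts by $-1$ on the zero-weight space of the standard representation.

\medskip
\noindent\textbf{R\'esum\'e.}
\textbf{Action du groupe de Weyl et formes d'espace compactes de signature $(p,p-2)$.}
Nous montrons que, pour $p\geq 3$, l'espace hyperbolique pseudo-riemannien $\HH^{p,p-2}$ n'a pas de quotient compact. Ceci couvre $\HH^{4,2}$ et $\HH^{8,6}$, o\`u les obstructions topologiques connues s'annulent, et ach\`eve la preuve de la conjecture de Kobayashi sur les formes d'espace en dimension au plus~$9$. L'obstruction provient de l'\'el\'ement le plus long du groupe de Weyl de $\SO(p,p-1)$ qui, pour $p$ pair, agit par $-1$ sur l'espace de poids nul de la repr\'esentation standard.
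\end{abstract}

\section{Introduction and main theorem}

Let $V$ be a real vector space with a symmetric bilinear form $\langle\cdot,\cdot\rangle$ of signature $(p,k)$, where $p,k\geq 1$. Its orthogonal group is $\Orth(p,k)$. Put $q=k-1$. The quadric
\[
\HH^{p,q}\coloneqq\{v\in V \mid \langle v,v\rangle=-1\}=\Orth(p,q+1)/\Orth(p,q)
\]
carries a metric of signature $(p,q)$ and constant curvature $-1$.

We fix an orthogonal splitting $V=V_+\oplus V_-$ into a positive and a negative definite subspace. Changing the sign of the form on $V_-$ gives a Euclidean norm $\|\cdot\|$. Let $K\subset\Orth(p,k)$ be the subgroup preserving this norm. When $p\geq k$, we write $\chi_1(g)\geq\dots\geq\chi_k(g)\geq 0$ for the logarithms of the $k$ largest singular values of $g\in\Orth(p,k)$. The $k$ smallest singular values are then the $e^{-\chi_i(g)}$. The symbol $\vcd$ stands for virtual cohomological dimension.

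\begin{definition}
We say that $\HH^{p,q}$ \emph{has a compact quotient} if some discrete subgroup of $\Orth(p,q+1)$ acts on it properly discontinuously and cocompactly.
\end{definition}

\begin{remark}
For $q\geq2$ the quadric is simply connected. It then has a compact quotient exactly when there is a closed, geodesically complete manifold of signature $(p,q)$ and constant negative curvature. Reversing the sign of the metric gives the corresponding statement for positive curvature and signature $(q,p)$.
\end{remark}

\begin{definition}
Let $p\geq k$. A finitely generated subgroup $\Gamma\subset\Orth(p,k)$, with word length $|\cdot|$, is \emph{Anosov} if there are $c,C>0$ such that $\chi_k(\gamma)\geq c|\gamma|-C$ for all $\gamma\in\Gamma$. (This is the Anosov property with respect to the stabilizer of an isotropic $k$-plane.)
\end{definition}

Le Floch and Smilga \cite{LFS} determined how the longest Weyl element $w_0$ acts on zero-weight spaces. Their motivation was that a vector negated by $w_0$ allows free groups to act properly on affine space. The basic case is the standard representation of $\SO(k+1,k)$ with $k$ odd \cite{Mar83,AMS02}. Those actions are not cocompact, and the central questions about proper actions concern compact quotients: Auslander's conjecture in the flat case, and Kobayashi's \emph{space form conjecture} in the curved case. We show that the same sign of $w_0$ is an obstruction in the curved case.

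The space form conjecture (see \cite{KY05}) asserts that $\HH^{p,q}$ has a compact quotient only if
\begin{equation}\label{eq:list}
q=0,\qquad\text{or}\quad (p,q)=(2n,1),\qquad\text{or}\quad (p,q)=(4n,3),\qquad\text{or}\quad (p,q)=(8,7).
\end{equation}
Compact quotients do exist in all these cases \cite{Kul81,KY05}. They do not exist for $p\leq q$ \cite{CM62,Wol62}, nor for $p$ odd and $q\geq1$ \cite{Kul81,Ben96,Tho15,Mor17}. The strongest restriction we know of is due to Kassel, Morita and Tholozan \cite{KMT}: the sphere $S^{p-1}$ must carry $q$ linearly independent vector fields. This leaves $\HH^{4,2}$ as the smallest undecided case. We know of no earlier treatment of it, nor of $\HH^{8,6}$.

\begin{theorem}\label{thm:main}
\leavevmode
\begin{enumerate}[label=(\roman*)]
\item\label{main anosov} For $p\geq3$, every Anosov subgroup $\Gamma$ of $\Orth(p,p-1)$ satisfies $\vcd(\Gamma)\leq p-1$.
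\item\label{main quotient} For $p\geq 3$, the space $\HH^{p,p-2}$ has no compact quotient. In particular, neither $\HH^{4,2}$ nor $\HH^{8,6}$ has one.
\item\label{main conjecture} The space form conjecture holds for $p\leq7$, and for all $(p,q)$ with $p+q\leq9$.
\end{enumerate}
\end{theorem}

\begin{example}\label{ex:hopf}
Let $p=4$ or $8$, let $D$ be the algebra of quaternions or of octonions, and take $V_+=D$ and $V_-=\operatorname{Im}D$. The isotropic planes $\{(uw,w)\mid w\in\operatorname{Im}D\}$, for $u$ in the unit sphere of $D$, are pairwise transverse and cover the null cone of $V$. We will see that the limit set of a counterexample to \ref{main anosov} would have exactly these properties. So the topology of the limit set alone gives no contradiction, and the proof must use the dynamics of~$\Gamma$.
\end{example}

The cases $p=4$ and $p=8$ are the new part of \ref{main anosov} and \ref{main quotient}; the others follow from the vector field problem. We do not prove the whole conjecture: the smallest case that our results leave open is $\HH^{8,2}$, in dimension $10$.

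Points \ref{main quotient} and \ref{main conjecture} are deduced from \ref{main anosov} in Section~\ref{sec:limit}. The deduction uses the sharpness theorem of Kassel and Tholozan \cite{KT}, who already combined it with bounds on the dimension of Anosov groups, such as those of \cite{CT20}, to rule out compact quotients of other spaces.

For point \ref{main anosov}, we build two measures on the boundary of a counterexample. The first comes from the null cone, which the limit set covers. The second comes from a $k$-dimensional affine space, into which the limit set injects because of the sign of $w_0$; this is shown in Section~\ref{sec:odd}. In Section~\ref{sec:proof} we prove that on small sets the first measure is negligible compared with the second, so that it vanishes. Estimating measures on shadows goes back to Sullivan \cite{Sul79}. Pozzetti, Sambarino and Wienhard \cite{PSW} made estimates of this kind for Anosov groups with a Lipschitz limit set. Here no regularity of the limit set is needed.

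\section{The limit set, and reduction to \ref{main anosov}}\label{sec:limit}

In this section $p\geq k\geq2$. Let $\mathcal F$ be the space of totally isotropic $k$-planes of $V$. Two planes $W,W'\in\mathcal F$ are \emph{transverse} if $W\cap W'^{\perp}=0$. If $\chi_k(g)>0$, let $U(g)\in\mathcal F$ be the span of the $k$ longest axes of the image under $g$ of the unit ball. We use the following two results.

\begin{theorem}[\cite{KT}; \cite{Kob89} for the dimension]\label{thm:KT}
If $\Gamma\subset\Orth(p,k)$ acts properly discontinuously and cocompactly on $\HH^{p,k-1}$, then $\Gamma$ is Anosov and $\vcd(\Gamma)=p$.
\end{theorem}

Indeed, the main theorem of \cite{KT} says that the distance from the Cartan projection of $\gamma$ to that of $\Orth(p,k-1)$ grows at least linearly in $|\gamma|$. The latter projection is the wall $\chi_k=0$.

\begin{theorem}[\cite{KLP18,BPS19}]\label{thm:boundary}
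An Anosov subgroup $\Gamma\subset\Orth(p,k)$ is word hyperbolic. There is a continuous equivariant map $\xi\colon\partial\Gamma\to\mathcal F$ which sends distinct points to transverse planes, and $U(\gamma_n)\to\xi(x)$ whenever $\gamma_n\to x\in\partial\Gamma$.
\end{theorem}

The next proposition recovers, for these spaces, the restriction of \cite{KMT}.

\begin{proposition}\label{prop:sphere}
Let $\Gamma\subset\Orth(p,k)$ be Anosov, with $\vcd(\Gamma)\geq p$. Then $\partial\Gamma$ is homeomorphic to $S^{p-1}$, and every nonzero isotropic vector lies in exactly one plane $\xi(x)$. Moreover $S^{p-1}$ carries $k-1$ linearly independent vector fields; in particular $p$ is even.
\end{proposition}

\begin{proof}
Each plane $\xi(x)$ is the graph of a linear map $A_x\colon V_-\to V_+$ preserving $\|\cdot\|$. Let $u\in V_-$ have norm $1$. Transverse planes meet only at $0$, so $x\mapsto A_xu$ is a continuous injection of $\partial\Gamma$ into the unit sphere $S^{p-1}$ of $V_+$.

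By \cite{BM91}, the \v Cech cohomology $\check H^{j}(\partial\Gamma,\ZZ)$ is nonzero for $j=\vcd(\Gamma)-1\geq p-1$. A proper compact subset of $S^{p-1}$ has no cohomology in these degrees. Hence $x\mapsto A_xu$ is a homeomorphism onto $S^{p-1}$, for every $u$. This proves the first two claims.

If $u_1,\dots,u_k$ is an orthonormal basis of $V_-$, then $A_xu_2,\dots,A_xu_k$ are orthonormal tangent vectors to $S^{p-1}$ at $A_xu_1$, and they depend continuously on this point.
\end{proof}

Point \ref{main quotient} follows from \ref{main anosov} and Theorem~\ref{thm:KT}, applied with $k=p-1$.

For point \ref{main conjecture}, suppose that $\HH^{p,q}$ has a compact quotient and that $q\geq1$. Then $p>q$ by \cite{CM62,Wol62}. By Theorem~\ref{thm:KT} and Proposition~\ref{prop:sphere}, $p$ is even and $S^{p-1}$ carries $q$ independent vector fields. The sphere $S^5$ carries only one \cite{Ada62}. So if $p\leq 7$ or $p+q\leq9$, the pair $(p,q)$ is one of
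\[
(2,1),\quad (4,1),\quad (4,2),\quad (4,3),\quad (6,1),\quad (8,1).
\]
All of these appear in \eqref{eq:list} except $(4,2)$, which \ref{main quotient} excludes.

\section{The sign of $w_0$: transverse families inject into an affine space}\label{sec:odd}

From now on $p=k+1$. We fix an orientation of $V$.

Let $W\in\mathcal F$. The form is positive definite on the line $W^\perp/W$. So the vectors $v\in W^\perp$ with $\langle v,v\rangle=1$ form two cosets of $W$, opposite to each other. To choose one of them, take a basis $e_1,\dots,e_k$ of $W$ and vectors $f_1,\dots,f_k\in V$ with $\langle e_i,f_j\rangle=\delta_{ij}$, and set
\[
\Aff(W)\coloneqq\{v\in W^\perp \mid \langle v,v\rangle=1,\ \det(e_1,\dots,e_k,v,f_1,\dots,f_k)>0\}.
\]
The determinant does not depend on the choice of the $f_j$, which are well defined modulo $W^\perp$. It does not depend on the basis of $W$ either, because the $f_j$ transform by the inverse transpose matrix. Thus $\Aff(W)$ is an affine space directed by $W$, and $g\Aff(W)=\Aff(gW)$ for $g\in\SO(k+1,k)$.

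If $W$ and $W'$ are transverse, then $W^\perp\cap W'^\perp$ is a positive line. It meets $\Aff(W)$ in a single point, which we call $\nu(W,W')$. The map $\nu$ is continuous and $\SO(k+1,k)$-equivariant. It is the neutral vector of Margulis \cite{Mar83}, as generalized in \cite{AMS02}. If we take the $f_j$ in $W'$, then exchanging $W$ and $W'$ exchanges $k$ pairs of columns in the determinant. Hence
\begin{equation}\label{eq:sign}
\nu(W',W)=(-1)^k\,\nu(W,W').
\end{equation}
This is the sign by which $w_0$ acts on the zero-weight space of the standard representation of $B_k$, namely the entry $\sigma_1$ in \cite[Table 1]{LFS}.

\begin{lemma}\label{lem:inject}
Suppose that $k$ is odd. If $W_0,W,W'\in\mathcal F$ are pairwise transverse, then $\nu(W_0,W)\neq\nu(W_0,W')$.
\end{lemma}

\begin{proof}
Suppose that both vectors equal $v$. By \eqref{eq:sign},
\[
-v=\nu(W,W_0)\in\Aff(W)\qquad\text{and}\qquad -v=\nu(W',W_0)\in\Aff(W').
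\]
In particular $-v\in W^\perp\cap W'^\perp$. By the definition of $\nu$, we get $\nu(W,W')=-v=\nu(W',W)$. This contradicts \eqref{eq:sign}.
\end{proof}

\section{Proof of \ref{main anosov}: that the boundary is not a sphere of dimension $k$}\label{sec:proof}

Let $k\geq2$, and suppose that $\Gamma\subset\Orth(k+1,k)$ is Anosov with $\vcd(\Gamma)\geq k+1$. By Proposition~\ref{prop:sphere}, $k$ is odd and $\partial\Gamma$ is a $k$-sphere. After passing to a subgroup of index at most two, we may assume that $\Gamma\subset\SO(k+1,k)$. We abbreviate
\[
S(\gamma)\coloneqq\chi_1(\gamma)+\dots+\chi_k(\gamma).
\]

\emph{The first measure.} Choose coordinates $(s,z,t)\in\RR^k\times\RR\times\RR^k$ on $V$, orthonormal for $\|\cdot\|$, in which $\langle v,v\rangle=z^2+2\,s\cdot t$. The cone of nonzero isotropic vectors carries a smooth $\Orth(k+1,k)$-invariant measure $m$, the quotient of Lebesgue measure by the differential of the quadratic form. On each of the two sheets $z=\pm\sqrt{-2\,s\cdot t}$ it is given by
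\begin{equation}\label{eq:m}
dm=\frac{ds\,dt}{2|z|}.
\end{equation}
The rest of the cone has measure zero. By Proposition~\ref{prop:sphere}, sending an isotropic vector to the unique $x$ such that it lies in $\xi(x)$ defines a map from the cone to $\partial\Gamma$. This map is continuous by compactness of $\partial\Gamma$. We obtain a nonzero Borel measure on $\partial\Gamma$:
\[
\mu(A)\coloneqq m\bigl(\{v \mid 0<\|v\|\leq1,\ v\in\xi(x)\text{ for some }x\in A\}\bigr).
\]
It has no atoms, since each plane $\xi(x)$ has dimension $k$ and the cone has dimension $2k$.

\emph{The second measure.} We give every affine space $\Aff(W)$ the $k$-dimensional Lebesgue measure induced by $\|\cdot\|$. For $b\in\partial\Gamma$, define
\[
\nu_b\colon\partial\Gamma\setminus\{b\}\to\Aff(\xi(b)),\qquad \nu_b(x)\coloneqq\nu(\xi(b),\xi(x)).
\]
This map is continuous, and it is injective by Lemma~\ref{lem:inject}. Fix $x_0\in\partial\Gamma$, and let $\lambda(A)$ be the Lebesgue measure of $\nu_{x_0}(A)$. By injectivity, $\lambda$ is a Borel measure on $\partial\Gamma\setminus\{x_0\}$. It is finite on compact subsets.

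\emph{Shadows.} Fix a metric $d$ on the compact space $\Gamma\cup\partial\Gamma$, and three disjoint closed topological $k$-balls $B_1,B_2,B_3\subset\partial\Gamma$. Choose $\eps>0$ so small that these balls are at mutual distance greater than $2\eps$. We also require that $d(g,y)\geq\eps$ whenever $g\in\Gamma$ is joined to $y\in\partial\Gamma$ by a geodesic ray through the identity. This is possible because such pairs have bounded Gromov product. The \emph{shadow} of $\gamma\in\Gamma$ is the compact set
\[
O(\gamma)\coloneqq\gamma\cdot\{y\in\partial\Gamma \mid d(y,\gamma^{-1})\geq\eps\}.
\]
If $\gamma$ lies on a geodesic ray from the identity to $x$, then $x\in O(\gamma)$. Conversely, by hyperbolicity there is $R$ such that, if $x\in O(\gamma)$, then $\gamma$ is within word distance $R$ of every such ray. Consequently:
\begin{itemize}
\item for each $n$, the shadows $O(\gamma)$ with $|\gamma|=n$ cover $\partial\Gamma$, with multiplicity at most some $N$ independent of $n$;
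\item the diameter of $O(\gamma)$ tends to $0$ as $|\gamma|\to\infty$.
\end{itemize}

We can now conclude, using Lemmas~\ref{lem:upper} and~\ref{lem:lower} below. Since $\mu\neq0$ and $\mu(\{x_0\})=0$, there is a compact set $A\subset\partial\Gamma\setminus\{x_0\}$ with $\mu(A)>0$. Let $A'$ be a compact neighbourhood of $A$ in $\partial\Gamma\setminus\{x_0\}$. Let $\Gamma_n$ be the set of $\gamma$ with $|\gamma|=n$ whose shadow meets $A$. For large $n$, all these shadows lie in $A'$. The two lemmas then give
\[
\mu(A)\leq\sum_{\gamma\in\Gamma_n}\mu(O(\gamma))
\leq\frac{C_1}{c_2}\sum_{\gamma\in\Gamma_n}e^{-(k-1)\chi_k(\gamma)}\,\lambda(O(\gamma))
\leq\frac{C_1}{c_2}\,N\,\lambda(A')\,e^{-(k-1)(cn-C)},
\]
where $c$ and $C$ are the constants in the Anosov property. As $k\geq 2$, the right-hand side tends to $0$ with $1/n$. This contradicts $\mu(A)>0$ and proves Theorem~\ref{thm:main}, subject to the two estimates that follow.

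\begin{lemma}\label{lem:upper}
There is $C_1>0$ such that $\mu(O(\gamma))\leq C_1\,e^{-S(\gamma)-(k-1)\chi_k(\gamma)}$ whenever $|\gamma|$ is large enough.
\end{lemma}

\begin{proof}
Write $\chi_i=\chi_i(\gamma)$ and $\gamma=hah'$, where $h,h'\in K$ and
\[
a(s,z,t)=\bigl((e^{\chi_i}s_i)_i,\ z,\ (e^{-\chi_i}t_i)_i\bigr).
\]
Then $h'U(\gamma^{-1})=\{s=0,\ z=0\}$, and so $h'U(\gamma^{-1})^\perp=\{s=0\}$.

We claim that there is $\theta>0$ with the following property. If $|\gamma|$ is large and $d(y,\gamma^{-1})\geq\eps$, then every $w\in\xi(y)$ is at Euclidean distance at least $\theta\|w\|$ from $U(\gamma^{-1})^\perp$. Otherwise we could extract sequences $\gamma_n^{-1}\to b\in\partial\Gamma$ and $y_n\to y\neq b$ along which the property fails for constants $\theta_n\to0$. By Theorem~\ref{thm:boundary}, we would get $\xi(y)\cap\xi(b)^\perp\neq0$, contradicting transversality.

Now let $v\in\xi(x)$ with $x\in O(\gamma)$ and $\|v\|\leq1$. Put $(s,z,t)=h'\gamma^{-1}v$. From $\|a(s,z,t)\|=\|v\|\leq1$ we get $|s_i|\leq e^{-\chi_i}$ for all $i$. The claim, applied to $w=\gamma^{-1}v$, gives
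\[
|t|\leq\theta^{-1}|s|\leq r\coloneqq\theta^{-1}\sqrt{k}\,e^{-\chi_k}.
\]
The measure $m$ is invariant under $h'\gamma^{-1}$. So by \eqref{eq:m},
\[
\mu(O(\gamma))\leq\int_{|s_i|\leq e^{-\chi_i}}\ \int_{|t|\leq r}\frac{dt\,ds}{\sqrt{2|s\cdot t|}}.
\]
By rotation and scaling, the inner integral equals $c_k\,r^{k-1/2}|s|^{-1/2}$ for a finite constant $c_k$ depending only on $k$. It is therefore at most $c_k\,r^{k-1/2}|s_k|^{-1/2}$. Integrating in $s$, we bound $\mu(O(\gamma))$ by a constant times
\[
e^{-(k-1/2)\chi_k}\cdot e^{-\chi_1-\dots-\chi_{k-1}}\cdot e^{-\chi_k/2}=e^{-S(\gamma)-(k-1)\chi_k}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:lower}
There is $c_2>0$ such that $\lambda(O(\gamma))\geq c_2\,e^{-S(\gamma)}$ whenever $x_0\notin O(\gamma)$.
\end{lemma}

\begin{proof}
Choose an interior point $y_j$ of each ball $B_j$. For $b\in\partial\Gamma\setminus B_j$, set
\[
r_j(b)\coloneqq\min_{y\in\partial B_j}\|\nu_b(y)-\nu_b(y_j)\|.
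\]
This function is continuous, and it is positive because $\nu_b$ is injective. Both $B_j$ and $\Aff(\xi(b))$ have dimension $k$. By invariance of domain, $\nu_b$ maps the interior of $B_j$ onto an open set, whose boundary lies in $\nu_b(\partial B_j)$. Hence $\nu_b(B_j)$ contains the Euclidean ball of $\Aff(\xi(b))$ with centre $\nu_b(y_j)$ and radius $r_j(b)$. By compactness, there is $c_2>0$ such that $\nu_b(B_j)$ has Lebesgue measure at least $c_2$ for all $j$ and all $b$ with $d(b,B_j)\geq\eps$.

Now take $b=\gamma^{-1}x_0$. Each of the two points $\gamma^{-1}$ and $b$ is at distance less than $\eps$ from at most one of the three balls. So some $B_j$ is at distance at least $\eps$ from both. In particular $\gamma B_j\subset O(\gamma)$, and by equivariance
\[
\nu_{x_0}(O(\gamma))\supset\nu_{x_0}(\gamma B_j)=\gamma\,\nu_b(B_j).
\]
The map $\gamma\colon\Aff(\xi(b))\to\Aff(\xi(x_0))$ is affine, and its linear part is the restriction of $\gamma$ to the $k$-plane $\xi(b)$. It therefore multiplies $k$-dimensional volume by at least the product of the $k$ smallest singular values of $\gamma$. This product is $e^{-S(\gamma)}$.
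\end{proof}

\begin{remark}
Both lemmas also hold for $k=1$, where the two exponents coincide. There is then no contradiction, in agreement with the existence of closed hyperbolic surfaces.
\end{remark}

\begin{thebibliography}{99}\small

\bibitem{AMS02} H.~Abels, G.~A.~Margulis, G.~A.~Soifer, On the Zariski closure of the linear part of a properly discontinuous group of affine transformations, J. Differential Geom. 60 (2002) 315--344.

\bibitem{Ada62} J.~F.~Adams, Vector fields on spheres, Ann. of Math. 75 (1962) 603--632.

\bibitem{Ben96} Y.~Benoist, Actions propres sur les espaces homog\`enes r\'eductifs, Ann. of Math. 144 (1996) 315--347.

\bibitem{BM91} M.~Bestvina, G.~Mess, The boundary of negatively curved groups, J. Amer. Math. Soc. 4 (1991) 469--481.

\bibitem{BPS19} J.~Bochi, R.~Potrie, A.~Sambarino, Anosov representations and dominated splittings, J. Eur. Math. Soc. 21 (2019) 3343--3414.

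\bibitem{CM62} E.~Calabi, L.~Markus, Relativistic space forms, Ann. of Math. 75 (1962) 63--76.

\bibitem{CT20} R.~Canary, K.~Tsouvkas, Topological restrictions on Anosov representations, J. Topol. 13 (2020) 1497--1520.

\bibitem{KLP18} M.~Kapovich, B.~Leeb, J.~Porti, A Morse lemma for quasigeodesics in symmetric spaces and Euclidean buildings, Geom. Topol. 22 (2018) 3827--3923.

\bibitem{KMT} F.~Kassel, Y.~Morita, N.~Tholozan, Compact quotients of homogeneous spaces and homotopy theory of sphere bundles, preprint.

\bibitem{KT} F.~Kassel, N.~Tholozan, Sharpness of proper and cocompact actions on reductive homogeneous spaces, arXiv:2410.08179.

\bibitem{Kob89} T.~Kobayashi, Proper action on a homogeneous space of reductive type, Math. Ann. 285 (1989) 249--263.

\bibitem{KY05} T.~Kobayashi, T.~Yoshino, Compact Clifford--Klein forms of symmetric spaces --- revisited, Pure Appl. Math. Q. 1 (2005) 591--663.

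\bibitem{Kul81} R.~S.~Kulkarni, Proper actions and pseudo-Riemannian space forms, Adv. Math. 40 (1981) 10--51.

\bibitem{LFS} B.~Le Floch, I.~Smilga, Action of Weyl group on zero-weight space, C. R. Math. Acad. Sci. Paris 356 (2018) 852--858; arXiv:1806.00347.

\bibitem{Mar83} G.~A.~Margulis, Free totally discontinuous groups of affine transformations, Dokl. Akad. Nauk SSSR 272 (1983) 785--788.

\bibitem{Mor17} Y.~Morita, A cohomological obstruction to the existence of compact Clifford--Klein forms, Selecta Math. 23 (2017) 1931--1953.

\bibitem{PSW} M.~B.~Pozzetti, A.~Sambarino, A.~Wienhard, Anosov representations with Lipschitz limit set, Geom. Topol. 27 (2023) 3303--3360.

\bibitem{Sul79} D.~Sullivan, The density at infinity of a discrete group of hyperbolic motions, Publ. Math. IH\'ES 50 (1979) 171--202.

\bibitem{Tho15} N.~Tholozan, Volume and non-existence of compact Clifford--Klein forms, arXiv:1511.09448.

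\bibitem{Wol62} J.~A.~Wolf, The Clifford--Klein space forms of indefinite metric, Ann. of Math. 75 (1962) 77--80.

\end{thebibliography}

\end{document}
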